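\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\U}{\mathcal{U}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}

\begin{document}
\title{Isomorphisms with arbitrary bound between Fourier algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the global structure of algebra isomorphisms between Fourier algebras of locally compact groups without open abelian subgroups, with no restriction on the norm. Every such isomorphism is the direct sum of a completely bounded map and a map which becomes completely bounded after composition with the inversion. For amenable groups, it is therefore induced by a mixed piecewise affine homeomorphism. Without amenability, we prove that Cohen's description still holds outside a set of invariant mean zero. This last result also holds for complete isomorphisms and arbitrary locally compact groups. In particular, each of the two groups has an open subgroup of finite index which embeds as an open subgroup of the other. The results apply to isomorphisms of Fourier--Stieltjes algebras as well.
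\end{abstract}
\maketitle

\section{Introduction and notation}

How much of a locally compact group $G$ can be read off from its Fourier algebra $A(G)$, or from its Fourier--Stieltjes algebra $B(G)$? If the norm is part of the data, then everything can: M.~Walter \cite{Wa} proved that an isometric algebra isomorphism $T:A(G)\to A(H)$ forces $G$ and $H$ to be topologically isomorphic, and H.~L.~Pham \cite{Ph} showed that a contractive one suffices. Following the work of N.~Kalton and G.~Wood \cite{KW} on $L_1(G)$, Y.~Kuznetsova and J.~Roydor \cite{KR} reached the same conclusion when $\|T\|_{cb}<\sqrt{3/2}$, or when $\|T\|\|T^{-1}\|$ is close enough to $1$. This leaves the question of what the algebra alone remembers. Since $A(G)$ is semisimple with spectrum $G$, any algebra isomorphism $T:A(G)\to A(H)$ is bounded and has the form
$$Tu=u\circ\phi$$
for a homeomorphism $\phi:H\to G$. The problem is to find these homeomorphisms.

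For abelian groups, P.~Cohen \cite{Co} proved that they are the piecewise affine ones, and B.~Host \cite{Ho} extended this to virtually abelian groups. M.~Ilie and N.~Spronk \cite[Theorem 3.7]{IS} (see also \cite{Da}) proved that if $G$ is amenable, every \emph{completely bounded} homomorphism $A(G)\to B(H)$ has the form $u\mapsto 1_Y\cdot(u\circ\alpha)$, with $Y$ in the open coset ring of $H$ and $\alpha:Y\to G$ continuous and piecewise affine. Neither hypothesis can simply be dropped. The theorem fails for free groups, and the isometry $u\mapsto\check u$, where $\check u(g)=u(g^{-1})$, is not of this form in general. One must therefore allow anti-affine pieces, which leads to the \emph{mixed} piecewise affine maps of \cite{Sp,AEK}. We refer to \cite{SST} for a recent account of the problem.

In Section 2, we show that complete boundedness of isomorphisms is automatic, up to the inversion, as soon as the groups are not abelian near the identity.

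\begin{thm}\label{main1}
Let $G$ and $H$ be locally compact groups, and suppose that $H$ has no open abelian subgroup. Let $T:A(G)\to A(H)$ be an algebra isomorphism, $Tu=u\circ\phi$, and put $K=\max(\|T\|,\|T^{-1}\|)$.
\begin{enumerate}
\item There is a partition $H=Y^+\sqcup Y^-$ into clopen sets, whose indicators are completely bounded multipliers of $A(H)$, such that the maps
$$u\mapsto 1_{Y^+}\,Tu\qquad\text{and}\qquad u\mapsto 1_{Y^-}\,T\check u$$
have completely bounded norm at most $36K^{12}$. Moreover, $\phi$ is affine or anti-affine on each left coset of some open subgroup of $H$.
\item If $H$ is amenable, then $\phi$ and $\phi^{-1}$ are mixed piecewise affine. Conversely, every homeomorphism with this property induces algebra isomorphisms $A(G)\to A(H)$ and $B(G)\to B(H)$.
\item Every algebra isomorphism $B(G)\to B(H)$ is composition with a homeomorphism and maps $A(G)$ onto $A(H)$. Hence (1) and (2) apply to its restriction.
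\end{enumerate}
\end{thm}

Part (1) is a counterpart, for isomorphisms of any norm, of the theorem of R.~Kadison \cite{Ka} on isometries which underlies \cite{Wa} and \cite{KR}. It says that the abstract algebra $A(H)$ determines its operator space structure, up to equivalence and up to passing to the opposite structure on a direct summand. No assumption of connectedness, total disconnectedness, unimodularity or countability is made.

In Section 3, we remove amenability. Cohen's description is then false, but we show that it is true almost everywhere, in the sense of the invariant mean on weakly almost periodic functions.

\begin{thm}\label{main2}
Let $G$ and $H$ be locally compact groups and let $T:A(G)\to A(H)$ be an algebra isomorphism, $Tu=u\circ\phi$. Suppose that
\begin{enumerate}
\item $H$ has no open abelian subgroup, or
\item $T$ and $T^{-1}$ are completely bounded.
\end{enumerate}
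Then there are an open normal subgroup $H_0$ of finite index in $H$, a negligible clopen set $N\subset H$ and a map $\alpha:H\to G$ with the following properties. On each coset of $H_0$, $\alpha$ is an affine or anti-affine homeomorphism onto an open coset of $G$, and $\phi=\alpha$ outside $N$.
\end{thm}

In particular, each of $G$ and $H$ has an open subgroup of finite index which is isomorphic to an open subgroup of the other. One cannot ask in general for both indices to be finite (Remark \ref{example}). For many groups, however, we obtain an exact classification (Corollary \ref{index}). For instance, $SL_d(\mathbb Q_p)$ is determined among all locally compact groups by either of the abstract algebras $A(G)$ and $B(G)$. We do not treat non-invertible homomorphisms. For groups with an open abelian subgroup and isomorphisms which are merely bounded, we obtain only a local statement (Corollary \ref{local}).

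As in \cite{KR}, we work with $T^*$, with an ultraproduct, and with the uniform discreteness of the $\lambda_g$'s. We take the ultraproduct of the groups, however, and its infinitesimal elements provide matrix units supported near any prescribed points. Testing $T^*$ on random matrices of rank one in these matrix units gives algebraic identities for $\phi$. Testing it on all matrices gives Schur multiplier estimates. The first step is in the spirit of the fourth moment method of W.~T.~Gowers and O.~Hatami \cite{GH}, and of J.~Arazy's analysis \cite{Ar} of embeddings of Schatten classes. The second is related to the automatic complete boundedness of module maps \cite{Sm}. The group $L$ below is modelled on groups of germs as in \cite{BEW}. Lemma \ref{isolated} is the Hilbert space argument of \cite{Ho}, and the use of stabilizers in Section 3 comes from stable group theory \cite{HrP}.

We now fix the notation; see \cite{Ey} for Fourier algebras and \cite{ER} for operator spaces. We write $\lambda$ for the left regular representation and $VN(G)=A(G)^*$ for the von Neumann algebra it generates, so that $T^*\lambda_h=\lambda_{\phi(h)}$. For a discrete group, we identify $g$ with $\lambda_g$, and an element of the von Neumann algebra with its family of coefficients in $\ell_2$. The canonical trace is $\tr$, and $\|x\|_p=\tr(|x|^p)^{1/p}$.

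For a map $\alpha$ into a group we put $\bar\alpha(h)=\alpha(h)^{-1}$. A map $\alpha$ defined on a coset is \emph{affine} if $\alpha(rs^{-1}t)=\alpha(r)\alpha(s)^{-1}\alpha(t)$, and \emph{anti-affine} if $\bar\alpha$ is affine. The open coset ring is the ring of sets generated by the open cosets. A map is \emph{mixed piecewise affine} if its domain has a finite partition into members of this ring, on each of which it agrees with a continuous affine or anti-affine map defined on an open coset.

For a kernel $k$ on $X\times X'$, let $\|k\|_S$ be the supremum of the Schur multiplier norms of its finite submatrices. Then $\|k\|_S\le C$ if and only if $k(x,x')=\langle\xi(x),\eta(x')\rangle$ for Hilbert space valued maps with $\|\xi\|\le C$ and $\|\eta\|\le1$ \cite[Theorem 5.1]{Pi}. We call a subset $E$ of a group a \emph{Herz--Schur set}, of norm $\|1_E(st)\|_S$, if this number is finite. The norm does not change when the ambient group is enlarged. For a clopen subset of a locally compact group, it is the completely bounded norm of multiplication by $1_E$ on the Fourier algebra \cite{BF}. The translates of $1_E$ lie in a bounded linear image of a Hilbert ball, so $1_E$ is weakly almost periodic. By Ryll-Nardzewski's theorem, the weakly almost periodic functions on any discrete group carry a unique invariant mean $\mu$ \cite{Bu}. A set is \emph{negligible} if it is a Herz--Schur set of mean zero. By uniqueness, $\mu$ is preserved by isomorphisms and anti-isomorphisms, and on a subgroup of index $r<\infty$ it is $1/r$ times the mean of that subgroup.

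\section{The case without open abelian subgroups}

Until the end of the proof of part (1), we keep the hypotheses of Theorem \ref{main1}, and $n$ denotes the least integer greater than $6K^4$. Note that $\bar\phi$ and the translates of $\phi$ induce isomorphisms with the same constant $K$.

Let $\U$ be an ultrafilter on the set of neighbourhoods $U$ of $e$ in $H$ which contains all the sets $\{U:U\subset U_0\}$. Let $\tilde H$ be the group of families $(h_U)$ in $H$ which converge along $\U$, two families being identified when they agree on a member of $\U$. We regard $\tilde H$ as a \emph{discrete} group. It contains $H$ as the constant families, and the limit is a homomorphism $\tilde H\to H$, whose kernel we denote by $I$. Define $\tilde G$ and its normal subgroup $J$ in the same way, with the same ultrafilter. Then $\phi$ extends coordinatewise to a bijection $\tilde H\to\tilde G$ with $\phi(hI)=\phi(h)J$. Let $\Phi:\ell_2(\tilde H)\to\ell_2(\tilde G)$ be the unitary defined by this bijection.

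\begin{lem}\label{ultra}
The map $\Phi$ sends $VN(\tilde H)$ onto $VN(\tilde G)$, and
$$K^{-1}\|x\|\le\|\Phi x\|\le K\|x\|,\qquad K^{-2}\|x\|_4^4\le\|\Phi x\|_4^4\le K^2\|x\|_4^4 .$$
\end{lem}
\begin{proof}
For $x=\sum_jc_jh^j\in\mathbb C[\tilde H]$, put $\|x\|_\U=\lim_\U\|\sum_jc_j\lambda_{h^j_U}\|_{VN(H)}$, and similarly on $\mathbb C[\tilde G]$. Then $\|\Phi x\|_\U\le K\|x\|_\U$. Testing on the indicator of a small neighbourhood of $e$ gives $\|x\|_\U\ge\|x\|_2$ \cite[Lemma 3.2]{KR}. Thus $\|\cdot\|_\U$ is a $C^*$-norm for which $\tr$ is continuous. By the GNS construction, $C^*_r(\tilde H)$ is a quotient of the completion, and the same holds for $\tilde G$.

By Kaplansky's theorem, a contraction $x\in VN(\tilde H)$ is therefore an $\ell_2$-limit of elements $x_k\in\mathbb C[\tilde H]$ with $\|x_k\|_\U\le1$. We have $\|\Phi x_k\|\le K$, and the balls of $VN(\tilde G)$ are closed in $\ell_2$, so $\|\Phi x\|\le K$. The same argument applies to $\Phi^{-1}$. The $L_4$ estimates follow by interpolation between $L_2$ and $L_\infty$ \cite{PX}.
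\end{proof}

Put $R=VN(I)$, and let $E$ be its centre-valued trace.

\begin{lem}\label{type}
The algebra $R$ is of type $\mathrm{II}_1$.
\end{lem}
\begin{proof}
The closed set of commuting pairs has empty interior in $H\times H$. Indeed, two commuting nonempty open sets would generate open subgroups with abelian intersection. Fix $m$. The maps $(x_1,\dots,x_m,y_1,\dots,y_m)\mapsto(x_i^{-1}x_k,y_j^{-1}y_l)$, for $i\ne k$ and $j\ne l$, are open. So every neighbourhood of $e$ contains $x_1,\dots,x_m,y_1,\dots,y_m$ for which none of these pairs commutes. Hence $I$ contains such elements too.

For $y=y_j^{-1}y_l$ with $j\ne l$, the conjugates $x_iyx_i^{-1}$ are distinct, so
$$\|E(y)\|_2^2\le\Big\|\frac1m\sum_ix_iyx_i^{-1}\Big\|_2^2=\frac1m .$$
Thus $\sum_{j,l}\|E(y_j^{-1}y_l)\|_2^2\le2m$. On the other hand, the Gram matrix of $m$ unitaries of $\bM_d$, for the normalized trace, has trace $m$ and rank at most $d^2$. Its squared Hilbert--Schmidt norm is therefore at least $m^2/d^2$. If $z$ is a central projection with $Rz$ of type $\mathrm I_d$, we get $\tr(z)m^2/d^2\le 2m$ for all $m$, so $z=0$.
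\end{proof}

\begin{lem}\label{units}
Let $f\in R$ be a projection with $E(f)=1/2m$, and let $\alpha_i,\beta_i$, $1\le i\le m$, be $*$-automorphisms of $R$. There are $v_1,\dots,v_m\in R$ with $v_i^*v_i=f$ such that the projections $\alpha_i(v_iv_i^*)$ are pairwise orthogonal, and so are the projections $\beta_i(v_iv_i^*)$.
\end{lem}
\begin{proof}
Suppose that $v_1,\dots,v_{i-1}$ are chosen. The range of $v_i$ has to be orthogonal to $2(i-1)$ given projections, each of centre-valued trace $1/2m$. The complement of their supremum has centre-valued trace at least $1/m$. By Lemma \ref{type}, it dominates a projection equivalent to $f$.
\end{proof}

Given $s_1,\dots,s_m,t_1,\dots,t_m\in H$, we apply this lemma twice with the same $f$. Taking $\alpha_i=\Ad s_i$ gives elements $v_i$, and taking $\alpha_j=\Ad t_j^{-1}$ gives elements $w_j$. The $\beta$'s are arbitrary for the moment. Then $e_{ij}=s_iv_iw_j^*t_j$ is supported in $s_it_jI$, and for $c\in\bM_m$,
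\begin{equation}\label{eq:units}
\Big\|\sum c_{ij}e_{ij}\Big\|=\|c\|,\qquad\Big\|\sum c_{ij}e_{ij}\Big\|_4^4=\frac1{2m}\Tr\big((c^*c)^2\big).
\end{equation}

The next lemma is the source of all the algebraic information. It concerns the identity
\begin{equation}\label{eq:rect}
\phi(st)\,\phi(s't)^{-1}=\phi(st')\,\phi(s't')^{-1}.
\end{equation}

\begin{lem}\label{rect}
Let $P_1,\dots,P_n,Q_1,\dots,Q_n$ be nonempty open subsets of $H$. There are $i\ne k$, $j\ne l$ and nonempty open sets $P\subset P_i$, $P'\subset P_k$, $Q\subset Q_j$, $Q'\subset Q_l$ such that one of $\phi$ and $\bar\phi$ satisfies \eqref{eq:rect} for all $(s,s',t,t')\in P\times P'\times Q\times Q'$.
\end{lem}
\begin{proof}
We show that for any points $s_1,\dots,s_n,t_1,\dots,t_n$, one of $\phi$ and $\bar\phi$ satisfies \eqref{eq:rect} at $(s_i,s_k,t_j,t_l)$ for some $i\ne k$ and $j\ne l$. This suffices, because it covers $\prod P_i\times\prod Q_j$ by finitely many relatively closed sets, one of which must have an interior point.

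Take $e_{ij}$ as above with $m=n$. Put $z_{ij}=\Phi(e_{ij})$ and $F(c)=2n\|\sum c_{ij}z_{ij}\|_4^4$. By Lemma \ref{ultra} and \eqref{eq:units},
$$K^{-2}\Tr\big((c^*c)^2\big)\le F(c)\le K^2\Tr\big((c^*c)^2\big).$$
Let $\xi_i,\eta_j,\gamma_{ij}$ be independent standard complex Gaussian variables. Then
$$\mathbb EF([\xi_i\eta_j])\ge K^{-2}\,\mathbb E\|\xi\|_2^4\,\mathbb E\|\eta\|_2^4\ge K^{-2}n^4,\qquad\mathbb EF([\gamma_{ij}])\le2K^2n^3 .$$
Expand the first expectation using $\mathbb E\,\xi_a\bar\xi_b\xi_c\bar\xi_d=\delta_{ab}\delta_{cd}+\delta_{ad}\delta_{bc}$, and the same formula for $\eta$. The two terms in which $\xi$ and $\eta$ are paired in the same way add up to the second expectation. The other two terms give
\begin{equation}\label{eq:wick}
\mathbb EF([\xi_i\eta_j])-\mathbb EF([\gamma_{ij}])
=2n\sum_{i,j,k,l}\Big(\tr(z_{ij}z_{kj}^*z_{kl}z_{il}^*)+\tr(z_{ij}z_{il}^*z_{kl}z_{kj}^*)\Big).
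\end{equation}
By H\"older's inequality, each trace has modulus at most $K^2/2n$.

Now $z_{ij}$ is supported in $g_{ij}J$, where $g_{ij}=\phi(s_it_j)$. So the first trace in \eqref{eq:wick} vanishes unless $g_{ij}g_{kj}^{-1}g_{kl}g_{il}^{-1}=e$, which is \eqref{eq:rect} for $\phi$. The second vanishes unless $g_{ij}g_{il}^{-1}g_{kl}g_{kj}^{-1}=e$, which is \eqref{eq:rect} for $\bar\phi$. If our claim failed, only the quadruples with $i=k$ or $j=l$ would contribute, and there are at most $2n^3$ of them. We would get $K^{-2}n^4\le6K^2n^3$, contrary to the choice of $n$.
\end{proof}

For $h\in H$ put
$$\theta_h(x)=\phi(h)^{-1}\phi(hx),\qquad\theta_h'(x)=\phi(xh)\phi(h)^{-1}=\phi(h)\theta_h(h^{-1}xh)\phi(h)^{-1}.$$
Let $Y^+$ be the set of $h$ such that $\theta_h(xy)=\theta_h(x)\theta_h(y)$ for all $x,y$ near $e$. This set is open, and the germs of $\theta_h$ and $\theta'_h$ at $e$ are locally constant on it. So $Y^+$ is partitioned into open sets according to the value of this pair of germs; we call them \emph{pieces}. Define $Y^-$ and its pieces in the same way from $\bar\phi$. If $h\in Y^+\cap Y^-$, the injective map $\theta_h$ is both multiplicative and anti-multiplicative near $e$, so $H$ has an open abelian subgroup. Hence $Y^+\cap Y^-=\emptyset$.

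\begin{lem}\label{pieces}
In Lemma \ref{rect}, we have $PQ\subset Y^+$ if the identity holds for $\phi$, and $PQ\subset Y^-$ if it holds for $\bar\phi$. The set $Y^+\cup Y^-$ is dense in $H$, and each of $Y^+$ and $Y^-$ has at most $36K^8$ pieces.
\end{lem}
\begin{proof}
Suppose that the identity holds for $\phi$. Fixing $s'$ and $t'$, we can write $\phi(st)=a(s)b(t)$ on $P\times Q$. Fix $(s,t)\in P\times Q$. For $x$ near $e$, put
$$\gamma(x)=a(s)^{-1}\phi(sxt)b(t)^{-1}=a(s)^{-1}a(sx)=b(xt)b(t)^{-1}.$$
From $\phi(sxyt)=a(sx)b(yt)$ we get $\gamma(xy)=\gamma(x)\gamma(y)$ near $e$. Since $\theta_{st}(x)=b(t)^{-1}\gamma(txt^{-1})b(t)$, we have $st\in Y^+$. The case of $\bar\phi$ is the same. Density follows, since the sets $P_iQ_j$ can all be placed in any given nonempty open set.

Suppose that $h_1,\dots,h_n\in Y^+$ have distinct germs $\theta_{h_i}$. Choose open sets $P_i\ni h_i$ and $Q_j\ni e$ such that $P_iQ_j$ lies in the piece of $h_i$. By the first assertion, Lemma \ref{rect} gives the identity for $\phi$. Then $\phi(st)\phi(s't)^{-1}$ does not depend on $t\in Q$, so $\theta_{st}$ and $\theta_{s't}$ have the same germ, a contradiction. Thus there are at most $6K^4$ germs $\theta_h$ with $h\in Y^+$. For the germs $\theta'_h$, take $P_i\ni e$ and $Q_j\ni h_j$, and read \eqref{eq:rect} as saying that $\phi(st')^{-1}\phi(st)$ does not depend on $s\in P$.
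\end{proof}

We now study one piece $Y$. Replacing $\phi$ by $\bar\phi$ if necessary, and then by $\theta_{h_0}$ with $h_0\in Y$ (which replaces $Y$ by $h_0^{-1}Y$), we may assume that $Y$ is \emph{normalized}: $e\in Y\subset Y^+$ and $\phi(e)=e$. Then $\phi$ is multiplicative near $e$, and
\begin{equation}\label{eq:Y}
Y=\{h:\ \phi(hx)=\phi(h)\phi(x)\text{ and }\phi(xh)=\phi(x)\phi(h)\text{ for }x\text{ near }e\}.
\end{equation}
Write $\hat h=(h,\phi(h))$ and $\Gamma=\{\hat h:h\in Y\}$. By \eqref{eq:Y}, $\Gamma$ is contained in the group
$$L=\{(h,g)\in H\times G:\ \phi(hxh^{-1})=g\phi(x)g^{-1}\text{ for }x\text{ near }e\}.$$
The sets $\{\hat x:x\in U\}$, for $U\subset Y$ a neighbourhood of $e$, form a base at the identity for a locally compact group topology on $L$, in which $\Gamma$ is open. The projections $p:L\to H$ and $q:L\to G$ are homomorphisms and local homeomorphisms. The kernel of $p$ is $\{e\}\times D$, where $D$ is the group of elements of $G$ with open centralizer. We regard $D$ as a discrete subgroup of $\tilde G$. It commutes with $J$ and meets $J$ trivially.

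To elements $a_i=(s_i,\sigma_i)$ and $b_j=(t_j,\tau_j)$ of $L$, $1\le i,j\le m$, not necessarily distinct, we associate
\begin{equation}\label{eq:d}
d_{ij}=\sigma_i^{-1}\phi(s_it_j)\tau_j^{-1},\qquad\Delta_{ij}=1_Y(s_it_j)\,d_{ij}.
\end{equation}
If $s_it_j\in Y$, then $(e,d_{ij})=a_i^{-1}\,\widehat{s_it_j}\,b_j^{-1}\in L$. So $\Delta_{ij}\in VN(D)$ in all cases.

\begin{lem}\label{schur}
For every $c\in\bM_m$,
\begin{equation}\label{eq:lower}
\|[c_{ij}1_Y(s_it_j)]\|\le K\,\|[c_{ij}\Delta_{ij}]\|.
\end{equation}
If $D_0$ is a subgroup of $D$ such that $d_{ij}\in D_0$ implies $s_it_j\in Y$, then
$$\|[c_{ij}1_{D_0}(d_{ij})\,d_{ij}]\|\le K\|c\|.$$
\end{lem}
\begin{proof}
The map $\phi:I\to J$ is a group isomorphism, so $\Phi:R\to VN(J)$ is a $*$-isomorphism. Construct $e_{ij}=s_iv_iw_j^*t_j$ by Lemma \ref{units}, using $\beta_i=\Phi^{-1}\circ\Ad\sigma_i\circ\Phi$ for the $v_i$ and $\beta_j=\Phi^{-1}\circ\Ad\tau_j^{-1}\circ\Phi$ for the $w_j$. Put $V_i=\sigma_i\Phi(v_i)$, $W_j=\tau_j^{-1}\Phi(w_j)$ and $f'=\Phi(f)$. Then $V_i^*V_k=\delta_{ik}f'$ and $W_j^*W_l=\delta_{jl}f'$.

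If $s_it_j\in Y$ and $x\in I$, then
$$\phi(s_ixt_j)=\phi(s_it_j)\phi(t_j^{-1}xt_j)=\sigma_id_{ij}\phi(x)\tau_j .$$
Hence $\Phi(e_{ij})=V_id_{ij}W_j^*$ in this case. So $\Phi$ maps $\sum c_{ij}1_Y(s_it_j)e_{ij}$ to $\sum c_{ij}V_i\Delta_{ij}W_j^*$, whose norm is at most $\|[c_{ij}\Delta_{ij}]\|$. With Lemma \ref{ultra} and \eqref{eq:units}, this proves \eqref{eq:lower}.

Let $\mathcal E:VN(\tilde G)\to VN(D_0)$ be the conditional expectation given by restriction of coefficients. Since $J\cap D_0=\{e\}$, we have $\mathcal E(f')=1/2m$. So $2m\,\mathcal E$ is unital and completely positive on $f'VN(\tilde G)f'$. Therefore the map
$$\Xi(c)=\Big[2m\,\mathcal E\Big(V_k^*\,\Phi\Big(\sum c_{ij}e_{ij}\Big)W_l\Big)\Big]_{k,l}$$
has norm at most $K$. The average of $u^*\Xi(ucu')u'^*$ over scalar diagonal unitaries $u,u'$ is the matrix $[c_{ij}\,2m\,\mathcal E(V_i^*\Phi(e_{ij})W_j)]$. The element $V_i^*\Phi(e_{ij})W_j$ is supported in $d_{ij}J$, so $\mathcal E$ annihilates it if $d_{ij}\notin D_0$. If $d_{ij}\in D_0$, this element is $f'd_{ij}$, which $2m\,\mathcal E$ sends to $d_{ij}$.
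\end{proof}

\begin{lem}\label{closed}
The piece $Y$ is closed. For all $a_i,b_j\in L$ and $c\in\bM_m$,
\begin{equation}\label{eq:upper}
\|[c_{ij}\Delta_{ij}]\|\le K\|c\|.
\end{equation}
The sets $\Gamma\subset L$ and $Y\subset H$ are clopen Herz--Schur sets, of norm at most $K$ and $K^2$ respectively.
\end{lem}
\begin{proof}
Let $h\in\overline Y$. If $\phi(hx)=\phi(h)\phi(x)$ for $x$ near $e$, then $h\in Y^+$, and so $h\in Y$ because the pieces are open and disjoint. Otherwise, the set $W=\{x\in Y:\phi(hx)\ne\phi(h)\phi(x)\}$ accumulates at $e$. In that case, choose $s_1,t_1,s_2,t_2,\dots$ as follows.
\begin{itemize}
\item Take $s_i\in Y$ so close to $h$ that $\phi(s_it_j)\ne\phi(s_i)\phi(t_j)$ for all $j<i$.
\item Take $t_j\in W$ so close to $e$ that $s_it_j\in Y$ and $\phi(s_it_j)=\phi(s_i)\phi(t_j)$ for all $i\le j$.
\end{itemize}
Apply Lemma \ref{schur} with $a_i=\hat s_i$, $b_j=\hat t_j$ and $D_0=\{e\}$. It shows that the triangular truncation on $\bM_m$ has norm at most $K$ for all $m$, which is false \cite{KP}. So $Y$ is closed, and $\Gamma$ is clopen in $L$.

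The set $Z=\{(h,g)\in L:h\notin Y,\ g=\phi(h)\}$ is closed in $L$. It has empty interior, since at an interior point $(h,g)$ the identities in \eqref{eq:Y} would hold. Given the $a_i$ and $b_j$, let $D_0$ be the countable group generated by those $d_{ij}$ for which $s_it_j\in Y$. As $Y$ is clopen, replacing every $a_i$ by $\hat xa_i$, with $x$ near $e$, does not change the $\Delta_{ij}$. By Baire's theorem, we can choose $x$ so that $\hat xa_i(e,d)b_j\notin Z$ for all $i,j$ and all $d\in D_0$. After this replacement, $d_{ij}\in D_0$ if and only if $s_it_j\in Y$. So Lemma \ref{schur} gives \eqref{eq:upper}.

Finally, $\tr\Delta_{ij}=1_\Gamma(a_ib_j)$, which gives the bound for $\Gamma$. Combining \eqref{eq:lower} and \eqref{eq:upper} gives the bound for $Y$ as a subset of $p(L)$, and hence of $H$.
\end{proof}

\begin{lem}\label{isolated}
Let $X$ be a nonempty topological space, and let $k:X\times X'\to\{0,1\}$ be continuous in the first variable, with $\|k\|_S<\infty$. Then $x\mapsto k(x,\cdot)$ is constant on some nonempty open set. In particular, a clopen Herz--Schur subset of a topological group has open left and right stabilizers.
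\end{lem}
\begin{proof}
Write $k(x,x')=\langle\xi(x),\eta(x')\rangle$, with $\|\eta\|\le1$ and with $\xi$ bounded and taking values in the closed span of $\eta(X')$. Then $\xi$ is weakly continuous, and $\|\xi(x)-\xi(y)\|\ge1$ whenever $k(x,\cdot)\ne k(y,\cdot)$. Choose $y$ with $\|\xi(y)\|^2>\sup\|\xi\|^2-1/2$. For $x$ near $y$,
$$\|\xi(x)-\xi(y)\|^2=\|\xi(x)\|^2-\|\xi(y)\|^2-2\operatorname{Re}\langle\xi(x)-\xi(y),\xi(y)\rangle<1 .$$
For a clopen Herz--Schur set $\Lambda$, apply this to $1_\Lambda(xx')$ and to $1_\Lambda(x'x)$.
\end{proof}

\begin{proof}[Proof of (1) of Theorem \ref{main1}]
There are finitely many pieces, they are closed, and their union is dense. Hence they form a partition of $H$ into clopen Herz--Schur sets.

Let $Y$ be a piece, which we normalize. By Lemmas \ref{closed} and \ref{isolated}, there is an open subgroup $\Sigma$ of $L$ with $\Sigma\Gamma\Sigma=\Gamma$. It is contained in $\Gamma$, so it is the graph of $\phi$ over an open subgroup $O$ of $H$. Thus $OYO=Y$, and $\phi$ is affine on each coset $hO\subset Y$. Intersecting the subgroups $O$ attached to the various pieces proves the last assertion of (1).

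Let $(c_h)_{h\in Y}$ be a finitely supported family in $\bM_r$. We claim that
\begin{equation}\label{eq:L}
K^{-1}\Big\|\sum c_h\otimes\lambda_h\Big\|\le\Big\|\sum c_h\otimes\lambda_{\hat h}\Big\|_{\bM_r(VN(L))}\le K\Big\|\sum c_h\otimes\lambda_h\Big\|.
\end{equation}
The outer norms may be computed in the open subgroup $H'=p(L)$. Write $H'=\bigsqcup_iOt_i$, choose $a_i\in L$ with $p(a_i)=t_i$, and define a section of $p$ by $\varsigma(xt_i)=\hat xa_i$ for $x\in O$. The bijection $(t,d)\mapsto\varsigma(t)(e,d)$ identifies $L_2(L)$ with $L_2(H')\otimes\ell_2(D)$. Let $d_{ij}$ and $\Delta_{ij}$ be associated by \eqref{eq:d} to the families $(a_i)$ and $(a_j^{-1})$.

Suppose that $h\in Y$, $t=yt_j$ and $ht=xt_i$, with $x,y\in O$. Then $t_it_j^{-1}\in Y$ and $\hat h=\hat x\,\widehat{t_it_j^{-1}}\,\hat y^{-1}$. Consequently
$$\hat h\,\varsigma(t)=\varsigma(ht)\,(e,d_{ij}).$$
Let $[X_{ij}]$ be the block matrix of $\sum c_h\otimes\lambda_h$ on $\bigoplus_i\mathbb C^r\otimes L_2(Ot_i)$. We have shown that $X_{ij}=0$ unless $t_it_j^{-1}\in Y$, and that $\sum c_h\otimes\lambda_{\hat h}=[X_{ij}\otimes\Delta_{ij}]$. Choose an orthonormal basis in each summand, and apply \eqref{eq:lower} and \eqref{eq:upper} to the finite sections of the resulting scalar matrix, repeating each $a_i$ as often as needed. This proves \eqref{eq:L}.

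The group $G$ has no open abelian subgroup, since $\phi(O)$ is open and isomorphic to $O$. By \eqref{eq:Y}, $\phi(Y)$ is a normalized piece for $\phi^{-1}$, with the same group $L$ up to the order of the coordinates. Applying \eqref{eq:L} to both $\phi$ and $\phi^{-1}$, we get
$$\Big\|\sum c_h\otimes\lambda_{\phi(h)}\Big\|\le K^2\Big\|\sum c_h\otimes\lambda_h\Big\|.$$
Multiplication by $1_Y$ has completely bounded norm at most $K^2$. So the adjoint of $u\mapsto1_YTu$ has completely bounded norm at most $K^4$ on the span of the $\lambda_h$. By normality and Kaplansky's theorem, the same bound holds on $VN(H)$. It remains to sum over the pieces, noting that translations are completely isometric and that $u\circ\bar\phi=T\check u$.
\end{proof}

\begin{proof}[Proof of (2) of Theorem \ref{main1}]
A group is amenable if and only if its Fourier algebra has a bounded approximate identity \cite{Le}. So $G$ is amenable. By (1) and the theorem of Ilie and Spronk, $Y^+$ and $Y^-$ belong to the open coset ring, and $\phi|_{Y^+}$ and $\bar\phi|_{Y^-}$ are piecewise affine. The same reasoning applies to $\phi^{-1}$.

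Conversely, composition with a mixed piecewise affine map sends $B(G)$ into $B(H)$, by \cite[Corollary 3.2]{IS} and the invariance of $B(G)$ under $u\mapsto\check u$. Homeomorphisms preserve compact supports, and $A(G)$ is the closure of the compactly supported elements of $B(G)$.
\end{proof}

\begin{proof}[Proof of (3) of Theorem \ref{main1}]
This part holds for arbitrary $G$ and $H$. Let $T:B(G)\to B(H)$ be an algebra isomorphism, and let $\Psi:B(H)^*\to VN(G)$ be the adjoint of its restriction to $A(G)$. For $h\in H$, the functional $\Psi(h)$ is multiplicative on $A(G)$, so it is $0$ or some $\lambda_{\phi(h)}$. Let $Y=\{h:\Psi(h)\ne0\}$.

On bounded subsets of a von Neumann algebra, the Mackey topology is the $\sigma$-strong$^*$ topology \cite{Ak}. So the normal map $\Psi$ is $\sigma$-strong$^*$ continuous on bounded sets. For a unit vector $\xi\in L_2(G)$, the function $1_Y(h)=\|\Psi(h)\xi\|$ is therefore continuous. If $Y\ne H$, take a nonzero $v\in A(H)$ vanishing on $Y$. Then $v\,Tw=0$, and hence $(T^{-1}v)w=0$, for all $w\in A(G)$. This forces $v=0$, a contradiction.

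Thus $Tw=w\circ\phi$ on $A(G)$, with $\phi:H\to G$ continuous. As $A(G)$ is an ideal without common zeros, the same formula holds on $B(G)$. The same argument for $T^{-1}$ shows that $\phi$ is a homeomorphism. So $T(A(G))=A(H)$, as in the proof of (2).
\end{proof}

\begin{cor}\label{local}
Let $G$ and $H$ be arbitrary locally compact groups, and suppose that $\phi$ induces an isomorphism $A(G)\to A(H)$. Then every point of $H$ lies in an open coset on which $\phi$ is affine or anti-affine.
\end{cor}
\begin{proof}
By Theorem \ref{main1}, we may assume that $H$ has an open abelian subgroup $H_1$. By translation, it suffices to consider the point $e$. The restriction of $T^{-1}$ to the maximal operator space $A(H_1)$ is completely bounded. So $\phi^{-1}$ is piecewise affine on $\phi(H_1)$ by \cite{IS}. In particular, it is affine on an open coset containing $\phi(e)$.
\end{proof}

\begin{rem}
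Amenability is needed in (2). Consider a permutation of the free generators of $\mathbb F_\infty$ without fixed points, extended by the identity on all other words. It induces a complete isomorphism of $A(\mathbb F_\infty)$ by \cite{HP}, and hence an automorphism of $A(\mathbb F_\infty\times SO(3))$. The underlying map is not mixed piecewise affine, because an infinite free set does not belong to the coset ring.
\end{rem}

\section{The non-amenable case}

We keep the hypotheses of Theorem \ref{main1} and the integer $n$. Let $\beta H$ be the compact space of ultrafilters on the set $H$, on which $H$ acts by left translation. Fix a minimal nonempty closed invariant subset $\M$ of $\beta H$. Finitely many translates of any nonempty open subset of $\M$ cover $\M$.

Let $Y$ be a normalized piece, with $\Gamma$, $L$, $p$ and $q$ as in Section 2. The set $X=\{\omega\in\M:Y\in\omega\}$ is clopen in $\M$. For $\omega\in X$, put
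$$\Gamma_\omega=\{a\in L:\ a\hat t\in\Gamma\text{ for $\omega$-almost all }t\in Y\}.$$

\begin{lem}\label{limit}
\begin{enumerate}
\item If $a\in\Gamma_\omega$, then $p(a)\omega\in X$ and $\Gamma_{p(a)\omega}=\Gamma_\omega a^{-1}$.
\item If $\omega\in\M$ and $s_1\omega,\dots,s_n\omega\in X$, then $s_is_k^{-1}\in p(\Gamma_{s_k\omega})$ for some $i>k$.
\item The map $\omega\mapsto\Gamma_\omega$ is locally constant on $X$.
\end{enumerate}
\end{lem}
\begin{proof}
Assertion (1) holds because $p(a)t\in Y$ and $a\hat t=\widehat{p(a)t}$ for $\omega$-almost all $t$.

For (2), the set $B=\{t:s_it\in Y\text{ for all }i\}$ belongs to $\omega$. For $i>k$, consider the map $t\mapsto\widehat{s_it}\,(\widehat{s_kt})^{-1}$ on $B$. If one of these maps is $\omega$-almost everywhere constant, its value lies in $\Gamma_{s_k\omega}$ and we are done. Otherwise, we can choose inductively $t_1,\dots,t_n\in B$ at which each of them takes $n$ distinct values. Then \eqref{eq:rect} fails for $\phi$ at $(s_i,s_k,t_j,t_l)$ whenever $i\ne k$ and $j\ne l$. This persists on small open neighbourhoods $P_i\ni s_i$ and $Q_j\ni t_j$, which we choose with $P_iQ_j\subset Y$. So Lemma \ref{rect} gives the identity for $\bar\phi$. By Lemma \ref{pieces}, $Y$ meets $Y^-$, a contradiction.

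For (3), the kernel $(\omega,a)\mapsto1_{\Gamma_\omega}(a)$ is continuous in $\omega$. Its finite submatrices have the form $[1_\Gamma(a_i\hat t_j)]$, so its Schur norm is at most $K$. By Lemma \ref{isolated}, every nonempty open subset of $X$ contains another one on which $\Gamma_\omega$ is constant.

Consider the systems $(U,s_1,\dots,s_r)$, with $r\ge0$ and $U\subset\M$ open and nonempty, such that:
\begin{itemize}
\item $s_kU\subset X$, and $\Gamma_{s_k\omega}=\Lambda_k$ does not depend on $\omega\in U$;
\item $s_is_k^{-1}\notin p(\Lambda_k)$ for $i>k$.
\end{itemize}
By (2) we have $r<n$, so we can take a system with $r$ maximal. Let $s\in H$ be such that $sU$ meets $X$. After shrinking $U$, we could append $s$ to the system without violating the first condition. By maximality, $ss_k^{-1}=p(a)$ for some $k$ and some $a\in\Lambda_k$. By (1), it follows that $s\omega\in X$ and $\Gamma_{s\omega}=\Lambda_ka^{-1}$ for all $\omega$ in the original set $U$. Since the translates of $U$ cover $\M$, this proves (3).
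\end{proof}

\begin{lem}\label{generic}
Every $\omega\in X$ contains a coset of an open subgroup of finite index on which, outside a negligible clopen set, $\phi$ agrees with an affine homeomorphism onto an open coset of $G$.
\end{lem}
\begin{proof}
Put $\Lambda=\Gamma_\omega$. On each finite subset of $L$, $\Lambda$ agrees with a right translate of $\Gamma$. So $\Lambda$ is a Herz--Schur set on which $p$ and $q$ are injective. It is invariant under the open left stabilizer of $\Gamma$, so it is clopen. By Lemma \ref{isolated}, the group $\Sigma=\{a\in L:\Lambda a=\Lambda\}$ is open. As $e\in\Lambda$, we have $\Sigma\subset\Lambda$. Hence $\Sigma$ is the graph of a topological isomorphism between the open subgroups $H_1=p(\Sigma)$ and $q(\Sigma)$.

Let $S=\{s\in H:s\omega\in X,\ \Gamma_{s\omega}=\Lambda\}$. By Lemma \ref{limit}(3) and minimality, $H=FS$ for a finite set $F$. By Lemma \ref{limit}(1) and (2), among any $n$ elements of $S$ there are two with $s_is_k^{-1}\in H_1$. So $H=FH_1F'$ with $F'$ finite. A group cannot be covered by finitely many cosets of subgroups of infinite index \cite{Ne}. Hence $r=[H:H_1]$ is finite, and $\omega$ contains a coset $H_1t_0$.

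For $t\in Y$, define $g_t\in\ell_\infty(\Sigma)$ by $g_t(a)=1_\Gamma(a\hat t)$. Each $g_t$ is the indicator of a Herz--Schur subset of $\Sigma$. The $g_t$ lie in a weakly compact set, since $1_\Gamma$ is weakly almost periodic. They converge pointwise to $1$ along $\omega$, since $\Sigma\subset\Gamma_\omega$. Hence they converge weakly, and $\lim_\omega\mu(g_t)=1$.

Now $p(\Gamma\cap\Sigma\hat t)$ is a clopen Herz--Schur subset of $H_1t$, and its mean in $H$ is $\mu(g_t)/r$. Distinct cosets $\Sigma\hat t$ give disjoint subsets, because $p$ is injective on $\Gamma$. So at most one coset $\Sigma\hat t$ above $H_1t_0$ has $\mu(g_t)>1/2$. It follows that $\Sigma\hat t$ equals a fixed coset $C$ for $\omega$-almost all $t$, and that $p(\Gamma\cap C)$ has mean $1/r$. The coset $C$ is the graph of the required affine map.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Consider case (1). Every $\omega\in\M$ contains a piece. Normalizing this piece involves a left translation of $H$, which preserves $\M$, and possibly the passage to $\bar\phi$. So Lemma \ref{generic} applies to every $\omega\in\M$, with ``affine or anti-affine'' in the conclusion.

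By compactness, there are finitely many cosets as in that lemma such that each $\omega\in\M$ contains one of them. They are unions of cosets of a single open normal subgroup $H_0$ of finite index. Since $\M$ is invariant, each coset of $H_0$ belongs to some $\omega\in\M$, and hence lies in one of these finitely many cosets. We obtain $\alpha$ and $N$ by restriction.

In case (2), put $C=SO(3)$. The map $T\otimes\id$ is an isomorphism from $A(G)\widehat\otimes A(C)=A(G\times C)$ onto $A(H\times C)$, induced by $\phi\times\id$. Case (1) applies to it. As $C$ is connected, the subgroup and the exceptional set that we obtain have the form $H_0\times C$ and $N\times C$. The set $N$ is negligible in $H$, by uniqueness of the mean. Let $\alpha'$ be the resulting map.

Each coset of $H_0$ contains a point $h\notin N$. The map $(x,k)\mapsto\alpha'(h,e)^{-1}\alpha'(hx,k)$ is a homomorphism or an anti-homomorphism on $H_0\times C$, and it is the identity on $\{e\}\times C$. So it is a homomorphism, and it sends $H_0\times\{e\}$ into the centralizer of $\{e\}\times C$, which is $G\times\{e\}$. Thus $\alpha'=\alpha\times\id$, where $\alpha$ has the required properties.
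\end{proof}

\begin{cor}\label{index}
Let $G$ be a locally compact group with no open abelian subgroup. Suppose that whenever an open subgroup of finite index in $G$ is isomorphic to another open subgroup of $G$, the two have the same index. For any locally compact group $H$, the following are equivalent:
\begin{enumerate}
\item $A(G)$ and $A(H)$ are isomorphic algebras;
\item $B(G)$ and $B(H)$ are isomorphic algebras;
\item $G$ and $H$ have isomorphic open subgroups of the same finite index.
\end{enumerate}
\end{cor}
\begin{proof}
If $G_1$ is an open subgroup of index $r$, then $B(G)\cong B(G_1)^r$. So (3) implies (2), and (2) implies (1) by Theorem \ref{main1}.

Assume (1). By Theorem \ref{main1} applied to $\phi^{-1}$, the group $H$ has no open abelian subgroup either. Let $H_0\subset H$ and $G_0\subset G$ be given by Theorem \ref{main2} for $\phi$ and $\phi^{-1}$. Let $\alpha_0:H_0\to G$ and $\beta_0:G_0\to H$ be any isomorphisms onto open subgroups. Put $H_1=H_0\cap\beta_0(G_0)$ and $G_1=\beta_0^{-1}(H_1)$. Then $G_1$ has finite index and is isomorphic to $\alpha_0(H_1)$. By the hypothesis on $G$, and by computing $[H:H_1]$ in two ways,
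\begin{align*}
[G:\alpha_0(H_0)]\,[H_0:H_1]&=[G:G_0]\,[G_0:G_1],\\
[H:\beta_0(G_0)]\,[G_0:G_1]&=[H:H_0]\,[H_0:H_1].
\end{align*}
So all these indices are finite, and
$$\kappa=\frac{[H:H_0]}{[G:\alpha_0(H_0)]}=\frac{[H:\beta_0(G_0)]}{[G:G_0]}$$
depends neither on $\alpha_0$ nor on $\beta_0$.

By Theorem \ref{main2}, each of the $[H:H_0]$ disjoint sets $\phi(hH_0\setminus N)$ has mean $\kappa/[H:H_0]$ in $G$. Hence $\kappa\le1$. The same argument for $\phi^{-1}$ gives $\kappa\ge1$. So $H_0$ and $\alpha_0(H_0)$ have the same index.
\end{proof}

\begin{rem}
Let $G=SL_d(k)$, where $d\ge2$ and $k$ is a non-archimedean local field. Every proper open subgroup of $G$ is compact \cite{Pr}. Hence Corollary \ref{index} applies, and its condition (3) says that $H\cong G$. Walter's conclusion thus holds for $G$ without any hypothesis on the norm or on $H$.
\end{rem}

\begin{rem}\label{example}
The hypothesis on indices cannot be omitted. Let
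$$G=SO(3)\times\mathbb Z_2^{(\mathbb N)}\times\mathbb Z_9^{(\mathbb N)},\qquad H=G\times\mathbb Z_3^{(\mathbb N)},$$
where $\mathbb Z_r^{(\mathbb N)}$ is the discrete direct sum of countably many cyclic groups of order $r$. Each of these groups is isomorphic to its product with $\mathbb Z_2$, and to an open subgroup of the other. Pe\l czy\'nski's decomposition method then gives algebra isomorphisms $A(G)\cong A(G)\oplus A(H)\cong A(H)$.

Yet $G$ and $H$ have no isomorphic open subgroups of finite index. Indeed, let $M$ be the group of components of an open subgroup of finite index. The image of $\{x\in M:3x=0\}$ in $M/3M$ is finite in the case of $G$, and infinite in the case of $H$.
\end{rem}

\end{document}
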